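\documentclass[a4paper,12pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\sR}{\mathbb{R}}
\newcommand{\sZ}{\mathbb{Z}}
\newcommand{\sH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\rB}{\mathrm{B}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
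\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\title{A rank dichotomy for uniqueness\\ in Poisson Boolean percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Poisson Boolean percolation on hyperbolic spaces, including $\sH^d$ and the Cayley graphs of hyperbolic groups. The grains are arbitrary compact connected sets, and we make no moment assumption beyond local finiteness. We prove that the unbounded cluster can be unique only if the density of grains exceeds a constant that depends on the space alone. We also prove that every non-degenerate model has a phase with infinitely many unbounded clusters.

Both statements fail in every symmetric space of higher rank, already for balls of finite mean volume. Thus a symmetric space of non-compact type has a non-uniqueness phase for all such Boolean models if and only if it has rank one.
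\end{abstract}

\section{Introduction}

\paragraph{Overview}
In a non-amenable space, a percolation model has two natural critical points. Unbounded clusters appear at $\lambda_c$, and they merge into a single one at $\lambda_u$. Benjamini and Schramm \cite{BS96} conjectured that the two points are distinct for Bernoulli percolation on every non-amenable transitive graph. Tykesson \cite{Tyk} took up the same question for Boolean percolation in the hyperbolic space $\sH^d$, where a ball is placed around each point of a Poisson process.

If the balls have random radii, the question makes sense as soon as their mean volume is finite, since otherwise they cover everything. Under this assumption alone, the expected volume of a cluster may be infinite at every intensity, and it is not even clear that $\lambda_u>0$. Non-amenability does not guarantee it. Pete and Rokob \cite{PR} found a Poisson process of finite sets, on the product of a tree with $\sZ^5$, that has a unique infinite cluster at arbitrarily low density.

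We show that this cannot happen in hyperbolic geometry, whatever the grains, and that it does happen for round balls in all symmetric spaces of higher rank.

\paragraph{Definition of the model}
Let $X$ be an unbounded proper geodesic metric space, and let $\Gamma$ be a discrete group acting on $X$ by isometries, properly and cocompactly. Fix a point $o\in X$ and a closed ball $\rB$ centered at $o$ whose translates under $\Gamma$ cover $X$. The closed ball with center $x$ and radius $r$ is written $\rB(x,r)$.

A \emph{grain} is a non-empty compact connected subset of $X$. Let $\nu$ be a $\Gamma$-invariant Borel measure on the space of grains. We assume that it is locally finite, that is,
\begin{equation}\label{cond:m}
m(\nu):=\nu(\{K: K\cap \rB\neq\emptyset\})<\infty .
\end{equation}
Under $\Prb_\lambda$, let $\eta$ be a Poisson process of grains with intensity $\lambda\nu$, and let $\cO$ be the union of its grains. A \emph{cluster} is a connected component of $\cO$. By \eqref{cond:m}, a bounded set meets finitely many grains, so two grains lie in the same cluster exactly when they are joined by a finite sequence of successively intersecting grains. Set
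\begin{align*}
\lambda_c&:=\inf\{\lambda>0:\ \Prb_\lambda(\text{some cluster is unbounded})>0\},\\
\lambda_u&:=\inf\{\lambda>0:\ \Prb_\lambda(\text{exactly one cluster is unbounded})>0\}.
\end{align*}
We call $\nu$ \emph{non-degenerate} if $\Prb_\lambda(\rB\subset\cO)>0$ for some, and hence every, $\lambda>0$. There are two main examples.

\emph{Balls in a symmetric space.} Let $X$ be a symmetric space of non-compact type and $\Gamma$ a cocompact lattice, which exists by \cite{Borel}. Place balls at the points of a Poisson process whose intensity is $\lambda$ times the volume, with independent radii of law $\mu$ on $(0,\infty)$. Let $\vol(r)$ be the volume of a ball of radius $r$. Since the Cheeger constant of $X$ is positive and its curvature is bounded, there are $h,h'>0$ such that
\begin{equation}\label{eq:vol}
\forall r\ge1,\ \forall s\ge0\qquad e^{hs}\vol(r)\le \vol(r+s)\le e^{h's}\vol(r).
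\end{equation}
Condition \eqref{cond:m} is therefore equivalent to
\begin{equation}\label{cond:mu}
\int \vol(r)\,d\mu(r)<\infty ,
\end{equation}
and the model is non-degenerate. If \eqref{cond:mu} fails, then \eqref{eq:vol} shows that each unit ball is almost surely covered, so that $\cO=X$ and $\lambda_c=\lambda_u=0$.

\emph{The Poisson zoo} \cite{PR}. At each vertex of a Cayley graph, place a Poisson$(\lambda)$ number of independent copies of a random finite connected set of vertices, and consider the subgraph induced by their union. This fits our setting if $X$ is the metric graph, $\rB$ is a ball of radius $1/2$ around a vertex, and each set is replaced by its closed $1/2$-neighborhood. Condition \eqref{cond:m} says that the mean size of the set is finite, and the model is again non-degenerate.

\paragraph{Non-uniqueness in hyperbolic spaces}
We say that $X$ is \emph{hyperbolic} if $\Gamma$ is a non-elementary Gromov hyperbolic group. This covers $\sH^d$ for $d\ge2$ and all other symmetric spaces of non-compact type and rank one.

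For balls of constant radius, Tykesson \cite{Tyk} proved that $\lambda_c<\lambda_u$ in $\sH^2$, and in $\sH^d$ when the radius is large. Dickson \cite{Dickson} treated random radii in $\sH^d$ using the spherical transform. His result applies once the radii are scaled up sufficiently, and it leaves open a range of tails between his integrability condition and complete coverage. For Bernoulli percolation, Hutchcroft \cite{Hut} proved non-uniqueness on all non-amenable quasi-transitive hyperbolic graphs. The last two proofs bound the two-point function as an operator on $L^2$. We do not use such bounds, and this allows us to work under \eqref{cond:m} alone.

\begin{thm}[Non-uniqueness under the minimal assumption]\label{thm:main}
Let $X$ be hyperbolic. There is $c=c(X,\Gamma,\rB)>0$ such that the following holds for every invariant $\nu$ satisfying \eqref{cond:m}.
\begin{enumerate}[(i)]
\item If $\lambda\, m(\nu)\le c$, then the number of unbounded clusters is almost surely $0$ or $\infty$. In particular, $\lambda_u\ge c/m(\nu)$.
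\item If $\nu$ is non-degenerate, then $\lambda_c<\lambda_u$. More precisely, $\lambda_c$ is finite, all clusters are almost surely bounded at $\lambda_c$, and there is $\ep>0$ such that, for each $\lambda\in(\lambda_c,\lambda_c+\ep]$, there are almost surely infinitely many unbounded clusters.
\end{enumerate}
\end{thm}

For balls of radius at least $1$ and for the Poisson zoo, $\lambda m(\nu)$ is at most a constant times $-\log\Prb_\lambda(o\notin\cO)$. We obtain two corollaries.

\begin{cor}[Rank one]\label{cor:rankone}
Consider the model of balls in a symmetric space $X$ of non-compact type and rank one. Then $\lambda_c<\lambda_u$ if and only if \eqref{cond:mu} holds. If the radii are at least $1$ and the unbounded cluster is unique, then $\Prb_\lambda(o\in\cO)\ge c(X)>0$.
\end{cor}

\begin{cor}[No sparse zoo with a unique cluster]\label{cor:zoo}
For every Cayley graph of a non-elementary hyperbolic group, there is $c>0$ such that every Poisson zoo with a unique infinite cluster has density at least $c$.
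\end{cor}

\begin{rk}
A group that admits factor of i.i.d.\ percolations with a unique infinite cluster and arbitrarily low density has fixed price one, by \cite{HP} and \cite{AW}. Corollary \ref{cor:zoo} says that Poisson zoos cannot provide such percolations on a hyperbolic group. This includes the fundamental groups of closed hyperbolic $3$-manifolds and the hyperbolic groups with property (T), where the first $\ell^2$-Betti number gives no obstruction. Our proof uses the BK inequality, and it does not apply to general factors of i.i.d.
\end{rk}

\paragraph{Uniqueness in higher rank}
In a symmetric space of rank at least two, two huge balls that are close somewhere remain close along a long wall. This phenomenon is due to Fr\k{a}czyk, Mellick and Wilkens \cite{FMW}, who proved it for the cells of the ideal Poisson--Voronoi tessellation. Greb\'ik and Recke \cite{GR} used it, under property (T), to show that the uniqueness threshold of Voronoi percolation tends to zero with the intensity. For Boolean percolation, a single radius law removes the non-uniqueness phase altogether.

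\begin{thm}\label{thm:main2}
Consider the model of balls in a symmetric space of non-compact type and rank at least two. Assume that $\mu$ satisfies \eqref{cond:mu} and that
\[
T(R):=\int_{[R,\infty)}\vol(r)\,d\mu(r)=R^{-o(1)}\qquad\text{as }R\to\infty .
\]
Then for every $\lambda>0$ there is almost surely exactly one unbounded cluster.
\end{thm}

The law with density proportional to $\ind_{r\ge2}/(r(\log r)^2\vol(r))$ satisfies these assumptions. Together with Corollary \ref{cor:rankone}, this gives a complete answer for symmetric spaces.

\begin{cor}[Rank dichotomy]
A symmetric space of non-compact type satisfies $\lambda_c<\lambda_u$ for every radius law of finite mean volume if and only if it has rank one.
\end{cor}

\paragraph{Main steps of the proof of Theorem \ref{thm:main}}
Since the expected size of a cluster may be infinite, we follow another quantity. The \emph{hull} of a set is the union of the geodesics between its points. We study the probability that the origin lies in the hull of a large cluster. If the unbounded cluster is unique, this probability equals one.

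\begin{description}
\item[Step 1: hulls have linear size.] The hull of a finite connected set is at most a constant times larger than the set, and only a small part of it consists of points where three long branches meet. By mass transport, a sparse invariant family of finite connected sets has sparse hulls, however large the sets are.

\item[Step 2: no percolation at $\lambda_c$.] An unbounded cluster would produce a positive density of points with three infinite branches. The bound of Step 1 excludes this at $\lambda_c$.

\item[Step 3: renormalization of hulls.] Suppose that the hull of a chain of sets contains the origin. Then either the hull of one of the sets passes nearby, or the chain splits into two disjoint chains whose hulls both pass nearby. The BK inequality turns this into a quadratic recursion, which keeps the probability small.

\item[Conclusion.] Applying Step 3 to the grains themselves gives (i). Applying it to the large critical clusters, together with a sprinkling, gives (ii).
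\end{description}

\paragraph{Organization of the paper}
Section \ref{sec:main} formulates one proposition for each step and derives Theorem \ref{thm:main} from them. The propositions are proved in Sections \ref{sec:hull}, \ref{sec:crit} and \ref{sec:renorm}. Section \ref{sec:main2} contains the proof of Theorem \ref{thm:main2}, and the appendix gives the form of the BK inequality that we use.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We first pass from $X$ to the group. Let $G$ be the graph on $\Gamma$ in which $u\ne v$ are adjacent if $u\rB\cap v\rB\neq\emptyset$. The \emph{trace} of a set $K\subset X$ is
\[
[K]:=\{v\in\Gamma:\ v\rB\cap K\neq\emptyset\}.
\]
The translates of $\rB$ form a locally finite closed cover of $X$. Hence a connected set has a connected trace, a set is bounded if and only if its trace is finite, and intersecting sets have intersecting traces. In particular $G$ is a connected, locally finite Cayley graph of $\Gamma$. We write $e$ for the identity, $d$ for the graph distance, $|v|:=d(e,v)$ and $\Lambda_r:=\{v:|v|\le r\}$.

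In Sections \ref{sec:main}--\ref{sec:renorm}, $X$ is hyperbolic. Define the Gromov product by
\[
(x|y)_v:=\tfrac12\big(d(v,x)+d(v,y)-d(x,y)\big),\qquad (x|y):=(x|y)_e .
\]
Hyperbolicity means that there is an integer $\delta\ge1$ such that
\begin{equation}\label{eq:hyp}
\forall v,x,y,z\in\Gamma\qquad (x|z)_v\ge\min\{(x|y)_v,(y|z)_v\}-\delta .
\end{equation}
We refer to \cite{BH} for background. The \emph{hull} of $A\subset\Gamma$ is
\[
\rH(A):=\{v\in\Gamma:\ (x|y)_v=0\text{ for some }x,y\in A\},
\]
the set of vertices on geodesics between points of $A$. For integers $t,R\ge0$, let $\Br_{t,R}(A)$ be the set of $v\in\Gamma$ for which there are $x_1,x_2,x_3\in A$ with
\[
d(v,x_i)\ge 2R\ \text{ for all }i,\qquad (x_i|x_j)_v\le t\ \text{ for all }i\neq j .
\]
We call these vertices \emph{branch points}. Let $\cA$ be the countable set of non-empty finite connected subsets of $G$. The first proposition is Step 1.

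\begin{prop}\label{prop:hull}
There are constants $C_0$ and $C(t)$, $t\ge0$, such that every $\Gamma$-invariant measure $\alpha$ on $\cA$ satisfies
\begin{align}
\alpha(\{A: e\in \rH(A)\})&\le C_0\,\alpha(\{A: e\in A\}),\label{eq:hull}\\
\alpha(\{A: e\in \Br_{t,R}(A)\})&\le \frac{C(t)}{R}\,\alpha(\{A: e\in A\})\qquad\text{for all } R\ge 3(t+\delta).\label{eq:branch}
\end{align}
\end{prop}

Inequality \eqref{eq:branch} is the input for Step 2.

\begin{prop}\label{prop:crit}
Let $\nu$ be non-degenerate and satisfy \eqref{cond:m}. Then $\lambda_c<\infty$, and all clusters are bounded $\Prb_{\lambda_c}$-almost surely.
\end{prop}

Inequality \eqref{eq:hull} is the input for Step 3. For an integer $D\ge0$, let $N_D$ be the number of clusters $C$ with $e\in[C]$ and $|[C]|>D$.

\begin{prop}\label{prop:renorm}
There is $c=c(X,\Gamma,\rB)>0$ with the following property. Let $\nu$ satisfy \eqref{cond:m}, and let $\lambda_0\ge0$ be such that all clusters are bounded $\Prb_{\lambda_0}$-almost surely. If $D\ge0$ and $\ep>0$ satisfy
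\begin{equation}\label{eq:criterion}
\E_{\lambda_0}[N_D]+\ep\, m(\nu)\,|\Lambda_D|\le c,
\end{equation}
then the number of unbounded clusters is $0$ or $\infty$, $\Prb_{\lambda_0+\ep}$-almost surely.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Item (i) is Proposition \ref{prop:renorm} with $\lambda_0=0$, $D=0$ and $\ep=\lambda$.

For item (ii), take $\lambda_0=\lambda_c$, which is allowed by Proposition \ref{prop:crit}. The variable $N_D$ is at most the number of grains meeting $\rB$, which is integrable. It tends to $0$ as $D\to\infty$, because all clusters are bounded. So we can fix $D$ with $\E_{\lambda_c}[N_D]\le c/2$, and then \eqref{eq:criterion} holds for all small $\ep>0$. At $\lambda_c+\ep$, an unbounded cluster exists with positive probability, hence almost surely by ergodicity (see Section \ref{sec:unique}). By Proposition \ref{prop:renorm}, there are infinitely many.
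\end{proof}

\section{Hulls of connected sets}\label{sec:hull}

Proposition \ref{prop:hull} follows from two deterministic estimates. The first is a discrete counterpart of the theorem of Benjamini and Eldan \cite{BE} on the volume of convex hulls in $\sH^d$. The second is a version for connected sets of the ``magic lemma'' of Benjamini and Schramm \cite{BS01}, which Hutchcroft \cite{Hut} brought to percolation on hyperbolic graphs. We prove both directly from \eqref{eq:hyp}.

\subsection{Two standard inequalities}

The second item below is the usual chain inequality for visual metrics; compare \cite[III.H.3.21]{BH}. Set $\rho(x,y):=2^{-(x|y)/(2\delta)}$.

\begin{lem}\label{lem:standard}
\begin{enumerate}[(a)]
\item Let $v,x,y\in\Gamma$. Every geodesic from $x$ to $y$ has a vertex $w$ with $d(v,w)\le (x|y)_v+2\delta+1$.
\item For $k\ge1$ and $x_0,\dots,x_k\in\Gamma$, we have $\rho(x_0,x_k)\le 2\sum_{i=1}^k\rho(x_{i-1},x_i)$.
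\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $w$ be the vertex of the geodesic at distance $\lfloor (v|y)_x\rfloor$ from $x$. Then
\[
d(x,w)\le d(v,x)-(x|y)_v\qquad\text{and}\qquad d(y,w)\le d(v,y)-(x|y)_v+1 .
\]
Thus both $2(x|w)_v$ and $2(w|y)_v$ are at least $d(v,w)+(x|y)_v-1$. Inequality \eqref{eq:hyp} gives $2(x|y)_v\ge d(v,w)+(x|y)_v-1-2\delta$, which is the claim.

(b) By \eqref{eq:hyp}, we have $\rho(x,z)\le\sqrt2\max\{\rho(x,y),\rho(y,z)\}$. We use induction on $k$. Let $\Sigma$ be the sum, and let $j$ be the first index at which the partial sum exceeds $\Sigma/2$. The sums over $i<j$ and over $i>j$ are both at most $\Sigma/2$. By induction, $\rho(x_0,x_{j-1})\le\Sigma$ if $j>1$, and $\rho(x_j,x_k)\le\Sigma$ if $j<k$. Also $\rho(x_{j-1},x_j)\le\Sigma$. At most two applications of the first inequality give $\rho(x_0,x_k)\le2\Sigma$.
\end{proof}

\subsection{The size of the hull}

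\begin{lem}\label{lem:hull}
There is $C_0$ such that $|\rH(A)|\le C_0|A|$ for every $A\in\cA$.
\end{lem}

\begin{proof}
After a translation, we may assume that $e\in A$. Let $V$ be the set of vertices on geodesics from $e$ to points of $A$. If $x,y\in A$ and $(x|y)_v=0$, then \eqref{eq:hyp} gives $(x|e)_v\le\delta$ or $(e|y)_v\le\delta$. By Lemma \ref{lem:standard}(a), $v$ is within distance $3\delta+1$ of $V$. It is therefore enough to bound $|V|$.

Let $a_0,\dots,a_n$ be a walk with range $A$ and $n<2|A|$. Fix $r\ge0$, let $V_r:=\{v\in V:|v|=r\}$, and put
\[
w_i^r:=2^{(r-|a_i|)/(2\delta)}\,\ind_{|a_i|\ge r}.
\]
For each $v\in V_r$, choose an index $i(v)$ such that $v$ lies on a geodesic from $e$ to $a_{i(v)}$, and set $W(v):=\sum_{i\le i(v)}w^r_i$. We claim that for $v,v'\in V_r$,
\begin{equation}\label{eq:close}
|W(v)-W(v')|<1\quad\Longrightarrow\quad d(v,v')\le 8\delta+2 .
\end{equation}

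Write $i=i(v)$ and $j=i(v')$, and assume $i\le j$. We first show that
\begin{equation}\label{eq:aiaj}
(a_i|a_j)\ge r-1-2\delta .
\end{equation}
This is clear if $i=j$, so let $i<j$. Since $\sum_{i<l\le j}w_l^r<1$, no $l\in(i,j]$ has $|a_l|=r$. As $|a_j|\ge r$ and $|a_l|$ changes by at most one at each step, we get $|a_l|>r$ for all $l\in(i,j]$. For these $l$, the bound $(a_{l-1}|a_l)\ge|a_l|-1$ gives
\[
\rho(a_{l-1},a_l)\le 2^{(1-r)/(2\delta)}\,w^r_l .
\]
By Lemma \ref{lem:standard}(b), $\rho(a_i,a_j)\le 2\cdot2^{(1-r)/(2\delta)}$, which is \eqref{eq:aiaj}.

Now $(v|a_i)=(v'|a_j)=r$. Applying \eqref{eq:hyp} twice, we find $(v|v')\ge r-1-4\delta$. Since $d(v,v')=2r-2(v|v')$, this proves \eqref{eq:close}.

By \eqref{eq:close}, we have $|V_r|\le|\Lambda_{8\delta+2}|\,(1+\sum_i w_i^r)$. Moreover $V_r$ is empty for $r\ge|A|$, and $\sum_r w_i^r\le (1-2^{-1/(2\delta)})^{-1}$ for each $i$. Summing over $r$ yields
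\[
|V|\le|\Lambda_{8\delta+2}|\Big(1+\frac{2}{1-2^{-1/(2\delta)}}\Big)|A| .\qedhere
\]
\end{proof}

\subsection{The number of branch points}

\begin{lem}\label{lem:branch}
For every $t\ge0$ there is $C(t)$ such that $|\Br_{t,R}(A)|\le C(t)|A|/R$ for all $A\in\cA$ and $R\ge3(t+\delta)$.
\end{lem}

\begin{proof}
Assume again that $e\in A$. We select points of $A$ one at a time, in stages $r=0,1,2,\dots$. At stage $r$, as long as it is possible, we select a point $z\in A$ such that
\[
|z|\ge r+R\qquad\text{and}\qquad (z|z')\le r\ \text{ for every previously selected }z'.
\]
No point is selected twice, since $(z|z)=|z|$. Let $Z$ be the set of selected points and $s(z)$ the stage at which $z$ is selected. By construction,
\begin{equation}\label{eq:maximal}
x\in A,\ |x|\ge r+R\quad\Longrightarrow\quad \exists z\in Z:\ s(z)\le r\ \text{ and }\ (x|z)>r .
\end{equation}

Fix a geodesic from $e$ to each $z\in Z$. Let $w(z)$ be its vertex at distance $s(z)$ from $e$, and consider the $R$ vertices that follow $w(z)$. These sets of $R$ vertices are disjoint. Indeed, if $z$ is selected after $z'$ and their sets share a vertex $p$, then $(z|z')\ge|p|>s(z)$, contrary to the selection rule. All these sets lie in $\rH(A)$, so Lemma \ref{lem:hull} gives $|Z|\le C_0|A|/R$. It remains to show that every branch point is within bounded distance of some $w(z)$.

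Let $v\in\Br_{t,R}(A)$, with associated points $x_1,x_2,x_3$, and put $t':=t+\delta$. By \eqref{eq:hyp}, at most one index $i$ satisfies $(e|x_i)_v>t'$. Let $x,y$ be two of the three points with $(e|x)_v\le t'$ and $(e|y)_v\le t'$. The definition of the Gromov product gives
\begin{align*}
|x|&=|v|+d(v,x)-2(e|x)_v\ \ge\ |v|+2R-2t',\\
(x|v)&=|v|-(e|x)_v\ \ge\ |v|-t',
\end{align*}
and the same bounds for $y$. It also gives
\[
u:=(x|y)=|v|-(e|x)_v-(e|y)_v+(x|y)_v\ \in\ [\,|v|-2t',\,|v|+t\,].
\]
Set $r:=\lceil u\rceil+\delta$, so that $r\le|v|+t'$. Since $R\ge3t'$, we have $|x|,|y|\ge r+R$. By \eqref{eq:maximal}, there are $z,z'\in Z$, selected by stage $r$, with $(x|z)>r$ and $(y|z')>r$. They are distinct, because $z=z'$ would give $u>r-\delta\ge u$. Two applications of \eqref{eq:hyp} show that $(z|z')\ge u-2\delta$.

By symmetry, we may assume that $z$ is selected after $z'$. Then $s(z)\ge(z|z')$, and so
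\[
|v|-2t'-2\delta\le s(z)\le |v|+t' .
\]
Write $w=w(z)$. We have $(w|z)=s(z)$, $(z|x)>s(z)$ and $(x|v)\ge|v|-t'$. Hence $(w|v)\ge|v|-2t'-4\delta$, and
\[
d(v,w)=|v|+s(z)-2(w|v)\le 5t'+8\delta .
\]
The lemma follows with $C(t):=C_0|\Lambda_{5t'+8\delta}|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hull}]
This is the mass transport principle \cite{BLPS1}. Let $\Phi$ stand for $\rH$ or $\Br_{t,R}$, and let $\kappa$ be the constant for which $|\Phi(A)|\le\kappa|A|$ by Lemma \ref{lem:hull} or \ref{lem:branch}. The function
\[
f(u,v):=\sum_{A\in\cA}\frac{\alpha(\{A\})}{|A|}\,\ind_{u\in\Phi(A)}\,\ind_{v\in A}
\]
satisfies $f(e,v)=f(v^{-1},e)$. Therefore
\[
\alpha(\{A:e\in\Phi(A)\})=\sum_v f(e,v)=\sum_u f(u,e)\le\kappa\,\alpha(\{A:e\in A\}).\qedhere
\]
\end{proof}

\section{No percolation at the critical point}\label{sec:crit}

For Bernoulli percolation on non-amenable Cayley graphs, the absence of critical percolation is due to Benjamini, Lyons, Peres and Schramm \cite{BLPS2}. In our setting it follows from the bound on branch points.

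We use the compactification $\overline\Gamma=\Gamma\cup\partial\Gamma$ by the Gromov boundary, through two standard facts. Every orbit of $\Gamma$ in $\partial\Gamma$ is infinite, because $\Gamma$ is non-elementary. If $U,U'\subset\overline\Gamma$ have disjoint closures, then $(x|y)$ is bounded for $x\in U\cap\Gamma$ and $y\in U'\cap\Gamma$.

\begin{proof}[Proof of Proposition \ref{prop:crit}]
By non-degeneracy and superposition of independent copies, $\Prb_\lambda(\rB\subset\cO)\to1$ as $\lambda\to\infty$. On a non-amenable Cayley graph, every invariant site percolation of density close enough to $1$ has an infinite component with positive probability \cite[Theorem 1.1]{BLPS1}. Applied to $\{v:v\rB\subset\cO\}$, this gives $\lambda_c<\infty$. If $\lambda_c=0$ there is nothing more to prove, so assume $\lambda_c>0$.

\medskip\noindent\emph{Upper bound on branching.}
Let $\cE_{t,R}$ be the event that $e\in\Br_{t,R}([C])$ for some cluster $C$. For $\lambda<\lambda_c$, let $\alpha(\{A\})$ be the expected number of clusters with trace $A$. The expected number of clusters meeting $\rB$ is at most $\lambda m(\nu)$. So \eqref{eq:branch} gives
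\begin{equation}\label{eq:upper}
\forall R\ge3(t+\delta)\qquad \Prb_\lambda(\cE_{t,R})\le C(t)\,\lambda_c\, m(\nu)/R .
\end{equation}
The event $\cE_{t,R}$ is increasing, and when it occurs it is witnessed by finitely many grains. In the monotone coupling, finitely many grains present at $\lambda_c$ are almost surely present at some $\lambda<\lambda_c$. Hence \eqref{eq:upper} also holds at $\lambda_c$.

\medskip\noindent\emph{Lower bound on branching.}
We work under $\Prb_{\lambda_c}$, and we assume for contradiction that an unbounded cluster exists with positive probability. Call an open set $U\subset\overline\Gamma$ \emph{charged} if, with positive probability, $[C]\cap U$ is infinite for some cluster $C$. Let $L$ be the set of points of $\partial\Gamma$ all of whose open neighborhoods are charged.

The set $L$ is not empty. Otherwise, finitely many uncharged sets would cover $\partial\Gamma$, and hence all but finitely many vertices, so that all traces of clusters would be finite. Since $L$ is $\Gamma$-invariant, it is infinite. We can thus choose three charged sets $U_1,U_2,U_3$ with disjoint closures. Fix an integer $t$ that bounds $(x|y)$ for all vertices $x,y$ in two different sets $U_i$.

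For $n$ large, each of the three increasing events
\[
\{\text{some cluster $C$ meets $\rB(o,n)$ and has $[C]\cap U_i$ infinite}\}
\]
has positive probability. So does the increasing event $\{\rB(o,n)\subset\cO\}$, by non-degeneracy and the FKG inequality for Poisson processes \cite[Theorem 20.4]{LP}. By FKG again, the four events occur together with positive probability. As $\rB(o,n)$ is connected, the trace of a single cluster then has infinitely many vertices in each $U_i$. In that case $\cE_{t,R}$ occurs for every $R$, which contradicts \eqref{eq:upper}.
\end{proof}

\section{Renormalization of hulls}\label{sec:renorm}

We now prove Proposition \ref{prop:renorm}. Let $\rH_\infty$ be the union of the hulls $\rH([C])$ over all unbounded clusters $C$.

\subsection{Hulls under uniqueness}\label{sec:unique}

Every event can be approximated by events that depend only on the grains contained in a bounded set. Distant translates of such events are independent. Hence $\Prb_\lambda$ is mixing, and in particular ergodic, under the action of $\Gamma$.

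\begin{lem}\label{lem:unique}
If the number of unbounded clusters is finite and non-zero with positive probability, then $\Prb_\lambda(e\in\rH_\infty)=1$.
\end{lem}

\begin{proof}
By ergodicity, this number is finite and non-zero almost surely. Let $(x_i)_{i\ge1}$ be a geodesic ray in $G$, and let $I_i$ be the indicator that $x_i$ belongs to the trace of an unbounded cluster. By mixing, $\frac1n\sum_{i\le n}I_i$ converges in $L^2$ to $\E_\lambda[I_1]>0$. So $I_i=1$ for infinitely many $i$, almost surely. The trace of one of the finitely many unbounded clusters then contains infinitely many $x_i$, and its hull contains $x_i$ for all large $i$. By invariance and Fatou's lemma,
\[
\Prb_\lambda(e\in\rH_\infty)=\liminf_{i\to\infty}\Prb_\lambda(x_i\in\rH_\infty)=1 .\qedhere
\]
\end{proof}

\subsection{Splitting a chain}

The \emph{depth} of a non-empty set $A\subset\Gamma$ is $\dep(A):=\min_{x,y\in A}(x|y)$. It vanishes exactly when $e\in\rH(A)$. By Lemma \ref{lem:standard}(a),
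\begin{equation}\label{eq:dephull}
\dep(A)\le2\delta\quad\Longrightarrow\quad \rH(A)\cap\Lambda_{4\delta+1}\ne\emptyset ,
\end{equation}
and by \eqref{eq:hyp},
\begin{equation}\label{eq:depunion}
A\cap A'\neq\emptyset\quad\Longrightarrow\quad \dep(A\cup A')\ge\min\{\dep(A),\dep(A')\}-\delta .
\end{equation}

\begin{lem}[Splitting lemma]\label{lem:split}
Let $A_1,\dots,A_n$ be sets of depth larger than $2\delta$, such that consecutive sets intersect and their union has depth $0$. Then there is $1\le j<n$ such that both $A_1\cup\dots\cup A_j$ and $A_{j+1}\cup\dots\cup A_n$ have depth at most $2\delta$.
\end{lem}

\begin{proof}
Let $j$ be the smallest index for which $P:=A_1\cup\dots\cup A_j$ has depth at most $2\delta$. Then $j\ge2$, and $P$ is the union of two intersecting sets of depth larger than $2\delta$. By \eqref{eq:depunion}, $\dep(P)>\delta$, and in particular $j<n$. The set $Q:=A_{j+1}\cup\dots\cup A_n$ meets $P$, and $\dep(P\cup Q)=0$. Using \eqref{eq:depunion} once more, we get $\dep(Q)\le\delta$.
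\end{proof}

\subsection{The recursion}

The recursion below has the same form as the one used by Gou\'er\'e \cite{Gouere} to prove that $\lambda_c>0$ in $\sR^d$. Here the induction runs over the length of a chain, at a fixed spatial scale.

\begin{proof}[Proof of Proposition \ref{prop:renorm}]
Set $b:=|\Lambda_{4\delta+1}|$ and $c:=1/(4b^3C_0)$. Write $\eta=\eta_0\cup\eta_1$, where $\eta_0$ and $\eta_1$ are independent Poisson processes of intensities $\lambda_0\nu$ and $\ep\nu$. We regard the pair as one marked Poisson process, with law $\Prb$.

\medskip\noindent\emph{Pieces and chains.}
A \emph{piece} is one of the following two objects. Each has a \emph{support}, which belongs to $\cA$.
\begin{itemize}
\item A finite family of grains of $\eta_0$ whose union $K$ is connected and satisfies $|[K]|>D$. Its support is $[K]$.
\item A single grain $K$ of $\eta_1$. Its support is the $D$-neighborhood of $[K]$ in $G$.
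\end{itemize}
A \emph{chain} is a finite sequence of pieces in which no point of $\eta$ is used twice and consecutive supports intersect. Its support is the union of the supports of its pieces. For $k\ge1$, define
\begin{align*}
\cE_k&:=\{\text{some chain of at most $k$ pieces has a support of depth }0\},\\
\cF_k&:=\{\text{some chain of at most $k$ pieces has a support of depth at most }2\delta\},
\end{align*}
and let $g_k:=\Prb(\cE_k)$. By \eqref{eq:dephull} and invariance, $\Prb(\cF_k)\le b\,g_k$.

\medskip\noindent\emph{One piece.}
Every piece of the first kind lies in a cluster of $\eta_0$, which is bounded and whose trace has more than $D$ vertices. Consider the family made of the traces of these clusters and of the supports of the pieces of the second kind. The expected number of its members that contain $e$ is at most the left-hand side of \eqref{eq:criterion}. On $\cE_1$, the hull of one of its members contains $e$. So \eqref{eq:hull}, applied to the mean measure of this family, gives
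\[
g_1\le C_0\,c=\frac1{4b^3}.
\]

\medskip\noindent\emph{Induction.}
Suppose that $\cE_{k+1}$ occurs and $\cF_1$ does not. By Lemma \ref{lem:split}, a chain that witnesses $\cE_{k+1}$ splits into two chains that witness $\cF_k$ and use disjoint sets of points of $\eta$. The BK inequality (Lemma \ref{lem:BK}) yields
\[
g_{k+1}\le \Prb(\cF_1)+\Prb(\cF_k)^2\le b\,g_1+b^2g_k^2 .
\]
If $g_k\le2bg_1$, the right-hand side is at most $bg_1(1+4b^3g_1)\le2bg_1$. By induction,
\begin{equation}\label{eq:small}
\Prb\Big(\bigcup_{k\ge1}\cE_k\Big)=\lim_{k\to\infty}g_k\le 2bg_1\le\frac12 .
\end{equation}

\medskip\noindent\emph{Conclusion.}
Let $C$ be an unbounded cluster of $\eta$. Call \emph{parts} of $C$ the clusters of $\eta_0$ and the grains of $\eta_1$ that it contains. The intersection graph of the parts is connected.

We assign to each part a piece whose support contains its trace. A grain of $\eta_1$, or a cluster of $\eta_0$ whose trace has more than $D$ vertices, is assigned to itself. Let $C'$ be any other part. It is a bounded cluster of $\eta_0$, so it differs from $C$ and must meet a grain $K$ of $\eta_1$. The set $[C']$ is connected, has at most $D$ vertices and meets $[K]$. It therefore lies in the support of the piece $K$, which we assign to $C'$.

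Intersecting parts receive pieces with intersecting supports, and two distinct assigned pieces use disjoint sets of points of $\eta$. Given $x,y\in[C]$, a shortest path in the intersection graph of the assigned pieces thus provides a chain whose support contains $x$ and $y$. It follows that $\{e\in\rH_\infty\}\subset\bigcup_k\cE_k$. By \eqref{eq:small} we have $\Prb(e\in\rH_\infty)\le1/2$, and Lemma \ref{lem:unique} completes the proof.
\end{proof}

\section{Uniqueness in higher rank: proof of Theorem \ref{thm:main2}}\label{sec:main2}

We use large balls as seeds and join them by sprinkling, as Dembin and Tassion \cite{DT} do in $\sR^d$. The gluing takes place along the walls mentioned in the introduction. For balls, these walls come from an elementary fact: in rank at least two, any two points of $X$ lie in an isometrically embedded Euclidean plane.

Fix $\lambda>0$ and write $\eta=\eta'\cup\eta''$, with two independent processes of intensity $\lambda/2$. With $h$ as in \eqref{eq:vol}, set
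\[
D_n:=\frac1h\log\frac{n}{T(2^n)} .
\]
This sequence increases to infinity, and $D_n=o(n)$ by assumption. For $n$ large, let $\cS_n(x)$ be the set of balls of $\eta'$ that have radius at least $2^n$ and meet $\rB(x,D_n)$.

\begin{lem}\label{lem:core}
Almost surely, exactly one cluster $C_*$ of $\eta'$ has the following property: for every $v\in\Gamma$, it contains all the balls of $\cS_n(vo)$ for all large $n$. This cluster is unbounded.
\end{lem}

\begin{proof}
By \eqref{eq:vol}, the Poisson variable $|\cS_n(o)|$ has mean at least $\frac\lambda2e^{hD_n}T(2^n)=\lambda n/2$. By the Borel--Cantelli lemma, $\cS_n(o)$ is almost surely non-empty for all large $n$.

Let $\cS_n^+$ be the set of balls of $\eta'$ that have radius at least $2^n$ and meet $\rB(o,2D_{n+1})$. By \eqref{eq:vol}, $|\cS_n^+|$ is a Poisson variable with mean at most $e^{o(n)}$. We show that, almost surely, for all large $n$ the balls of $\cS_n^+$ lie in a single cluster of $\eta'$.

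Fix $r_0>0$ with $\mu([r_0,2r_0])>0$, and call a ball of $\eta'$ \emph{small} if its radius is in $[r_0,2r_0]$. Call a geodesic segment \emph{open} if it is covered by the small balls centered within distance $r_0/4$ of it. Placing points at spacing $r_0/2$ along the segment, we see that a segment of length $L$ is open with probability at least $q^{L+1}$, for some $q=q(X,\lambda,\mu)\in(0,1)$. For $n$ large, the small balls are independent of $\cS_n^+$.

Condition on $\cS_n^+$, and let $\rB(x,r)$ and $\rB(y,r')$ be two disjoint balls in this set. The distance $\ell$ between $x$ and $y$ satisfies $0<\ell-r-r'\le4D_{n+1}$. Take a Euclidean plane through $x$ and $y$, with coordinates in which $x=(0,0)$ and $y=(\ell,0)$. Consider the segments
\[
[r-1,\ \ell-r'+1]\times\{jr_0\},\qquad j\in\sZ,\quad 0\le jr_0\le 2^{n/2}.
\]
Each of them joins the two balls, because $(s-1)^2+2^n\le s^2$ for $s\ge2^n$. They are at distance at least $r_0$ from each other, so they are open independently. The probability that none is open is at most
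\[
\exp\big(-r_0^{-1}\,2^{n/2}\,q^{4D_{n+1}+3}\big)\le\exp(-2^{n/3})
\]
for $n$ large. The expected number of pairs of balls in $\cS_n^+$ is at most $e^{o(n)}$, so the Borel--Cantelli lemma proves our claim.

Both $\cS_n^+$ and $\cS_{n+1}^+$ contain $\cS_{n+1}(o)$, which is eventually non-empty. Hence one cluster $C_*$ contains $\cS_n^+$ for all large $n$. It is unbounded. It has the stated property because, for each $v$, we have $\cS_n(vo)\subset\cS_n^+$ when $n$ is large. No other cluster has this property, again because $\cS_n(o)$ is eventually non-empty.
\end{proof}

It remains to attach every unbounded cluster to $C_*$. We follow the argument of H\"aggstr\"om and Peres \cite{HaP}.

\begin{proof}[Proof of Theorem \ref{thm:main2}]
The characterization in Lemma \ref{lem:core} shows that $C_*$ is a $\Gamma$-equivariant function of $\eta'$. Let $\widetilde\eta$ be the set of balls of $\eta$ that do not meet $C_*$. For $v\in\Gamma$, let $f(v)$ be the integer part of the distance from $vo$ to $C_*$.

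Almost surely, for every unbounded cluster $C$ of $\widetilde\eta$, the minimum of $f$ on $[C]$ is attained at infinitely many vertices. To see this, for each unbounded $C$ with finitely many minimizers, let every vertex of $[C]$ share a unit mass equally among them. The expected mass sent by $e$ is at most $\lambda m(\nu)<\infty$, whereas each minimizer receives an infinite mass. By the mass transport principle, there is almost surely no such $C$.

Thus, for each unbounded cluster $C$ of $\widetilde\eta$, there are $k<\infty$ and an unbounded set of points that lie within distance $k$ of both $C$ and $C_*$. A ball of radius at least $k+1$ centered within distance $1$ of one of these points meets both $C$ and $C_*$. Since $\mu$ has unbounded support, the set of such balls has infinite intensity.

Given $\eta'$ and $\widetilde\eta$, the balls of $\eta''$ that meet $C_*$ form a Poisson process, whose intensity is that of $\eta''$ restricted to such balls. So, almost surely, each of the countably many unbounded clusters of $\widetilde\eta$ is joined to $C_*$ by a ball of $\eta''$. An unbounded cluster of $\eta$ not containing $C_*$ would be an unbounded cluster of $\widetilde\eta$ that is not joined to $C_*$. Hence the cluster of $\eta$ containing $C_*$ is the only unbounded one.
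\end{proof}

\appendix
\section{The BK inequality for Poisson processes}

We need the inequality of van den Berg and Kesten \cite{BK} for a Poisson process on a general space. This version is well known. We deduce it from the discrete one by sampling the process in two stages, a device also used in \cite{ABGM}.

Let $\eta$ be a Poisson process with $\sigma$-finite intensity $\sigma$. Fix a measurable family of finite configurations, called \emph{witnesses}. Let $\cF$ be the event that $\eta$ contains a witness, and $\cF\circ\cF$ the event that it contains two witnesses with no point in common. Points are counted with multiplicity.

\begin{lem}\label{lem:BK}
We have $\Prb(\cF\circ\cF)\le\Prb(\cF)^2$.
\end{lem}

\begin{proof}
Since witnesses are finite, monotone convergence reduces the claim to the case where $\sigma$ has finite total mass $|\sigma|$. Let $\Pi$ be a Poisson process of intensity $n\sigma$. Given $\Pi$, let $\eta$ and $\eta^*$ be independent subsets that keep each point with probability $1/n$. Each of them is a Poisson process of intensity $\sigma$. The discrete BK inequality, applied given $\Pi$, shows that
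\[
\Prb(\eta\in\cF\circ\cF)\le\E\big[\Prb(\eta\in\cF\mid\Pi)^2\big]=\Prb(\eta\in\cF,\ \eta^*\in\cF).
\]
The processes $\eta\setminus\eta^*$ and $\eta^*\setminus\eta$ are independent Poisson processes of intensity at most $\sigma$, and $\eta\cap\eta^*$ has intensity $\sigma/n$. As $\cF$ is increasing, the right-hand side is at most $\Prb(\cF)^2+|\sigma|/n$. Let $n\to\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} M.~Ab\'ert and B.~Weiss. Bernoulli actions are weakly contained in any free action. \emph{Ergodic Theory Dynam. Systems} 33 (2013).

\bibitem{ABGM} D.~Ahlberg, E.~Broman, S.~Griffiths and R.~Morris. Noise sensitivity in continuum percolation. \emph{Israel J. Math.} 201 (2014).

\bibitem{BE} I.~Benjamini and R.~Eldan. Convex hulls in the hyperbolic space. \emph{Geom. Dedicata} 160 (2012).

\bibitem{BLPS1} I.~Benjamini, R.~Lyons, Y.~Peres and O.~Schramm. Group-invariant percolation on graphs. \emph{Geom. Funct. Anal.} 9 (1999).

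\bibitem{BLPS2} I.~Benjamini, R.~Lyons, Y.~Peres and O.~Schramm. Critical percolation on any nonamenable group has no infinite clusters. \emph{Ann. Probab.} 27 (1999).

\bibitem{BS96} I.~Benjamini and O.~Schramm. Percolation beyond $\sZ^d$, many questions and a few answers. \emph{Electron. Comm. Probab.} 1 (1996).

\bibitem{BS01} I.~Benjamini and O.~Schramm. Recurrence of distributional limits of finite planar graphs. \emph{Electron. J. Probab.} 6 (2001).

\bibitem{BK} J.~van den Berg and H.~Kesten. Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} 22 (1985).

\bibitem{Borel} A.~Borel. Compact Clifford--Klein forms of symmetric spaces. \emph{Topology} 2 (1963).

\bibitem{BH} M.~R. Bridson and A.~Haefliger. \emph{Metric Spaces of Non-Positive Curvature}. Springer, 1999.

\bibitem{DT} B.~Dembin and V.~Tassion. Almost sharp sharpness for Poisson Boolean percolation. arXiv:2209.00999.

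\bibitem{Dickson} M.~Dickson. Non-uniqueness phase in hyperbolic marked random connection models using the spherical transform. arXiv:2412.12854.

\bibitem{FMW} M.~Fr\k{a}czyk, S.~Mellick and A.~Wilkens. Poisson--Voronoi tessellations and fixed price in higher rank. arXiv:2307.01194.

\bibitem{Gouere} J.-B. Gou\'er\'e. Subcritical regimes in the Poisson Boolean model of continuum percolation. \emph{Ann. Probab.} 36 (2008).

\bibitem{GR} J.~Greb\'ik and K.~Recke. Poisson--Voronoi percolation in higher rank. Preprint, 2025.

\bibitem{HaP} O.~H\"aggstr\"om and Y.~Peres. Monotonicity of uniqueness for percolation on Cayley graphs: all infinite clusters are born simultaneously. \emph{Probab. Theory Related Fields} 113 (1999).

\bibitem{Hut} T.~Hutchcroft. Percolation on hyperbolic graphs. \emph{Geom. Funct. Anal.} 29 (2019).

\bibitem{HP} T.~Hutchcroft and G.~Pete. Kazhdan groups have cost 1. \emph{Invent. Math.} 221 (2020).

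\bibitem{LP} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2017.

\bibitem{PR} G.~Pete and S.~Rokob. Nonamenable Poisson zoo. Preprint, 2025.

\bibitem{Tyk} J.~Tykesson. The number of unbounded components in the Poisson Boolean model of continuum percolation in hyperbolic space. \emph{Electron. J. Probab.} 12 (2007).

\end{thebibliography}
\end{document}
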